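\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Non-uniqueness of trace-scaling actions]{On the non-uniqueness of trace-scaling actions on $L(\F_\infty)\otimes B(\ell^2)$}
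\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that R\u{a}dulescu's trace-scaling flow on $L(\F_\infty)\otimes B(\ell^2)$ is not unique. We construct continuum many non-isomorphic type ${\rm III_1}$ factors with this continuous core. None of them is a free Araki-Woods factor, and they cannot be classified by countable structures. The same holds for discrete cores: for every nontrivial countable subgroup $\Gamma\subset\R_+^*$, there is such a family of full factors with $\Sd$ invariant $\Gamma$ and with an almost periodic state whose centralizer is $L(\F_\infty)$. Thus the free analogues of the uniqueness theorems of Connes and Haagerup fail in type ${\rm III_\lambda}$ for every $0<\lambda\leq1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{dykema97}, Dykema showed that the type ${\rm III}$ factors arising from free products of finite dimensional algebras have centralizer $L(\F_\infty)$, and hence discrete core $L(\F_\infty)\otimes B(\ell^2)$. He asked whether they are classified by Connes' $\Sd$ invariant, and in Question 9.1 he proposed to decide this by identifying the trace-scaling automorphism of the core. Shlyakhtenko \cite{shlya97} supplied the natural models. For every nontrivial countable subgroup $\Gamma\subset\R_+^*$, there is exactly one almost periodic free Araki-Woods factor $T_\Gamma$ with $\Sd(T_\Gamma)=\Gamma$, and its discrete core is again $L(\F_\infty)\otimes B(\ell^2)$. Houdayer \cite{houdayer} identified free products of $2\times2$ matrix algebras, among others, with these models. Hartglass and Nelson then settled the finite dimensional case.

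\begin{theo}[Houdayer \cite{houdayer}, Hartglass-Nelson \cite{HN}]\label{known}
Let $A_1,A_2\neq\C$ be finite dimensional von Neumann algebras with faithful states, not both tracial. Their free product is the direct sum of $T_\Gamma$ and a possibly zero finite dimensional algebra, where $\Gamma$ is generated by the eigenvalues of the two modular operators.
\end{theo}

These proofs use the free product structure. They leave open whether the core alone forces the conclusion: \emph{is every type ${\rm III}$ factor with core $L(\F_\infty)\otimes B(\ell^2)$ a free Araki-Woods factor?} For the hyperfinite core, the corresponding statement is a central part of the classification of injective factors.

\begin{theo}[Connes \cite{connes75,connes76}, Haagerup \cite{haagerup}]\label{CH}
Up to conjugacy, the hyperfinite ${\rm II_\infty}$ factor has a unique automorphism scaling the trace by a given $\lambda\in\,]0,1[$, and a unique trace-scaling flow.
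\end{theo}

R\u{a}dulescu \cite{radulescu} constructed a trace-scaling flow on $L(\F_\infty)\otimes B(\ell^2)$ in 1992. It is dual to the free Araki-Woods factor of the regular representation of $\R$ \cite{shlya98}. Whether it is the only such flow is recorded as an open problem by Chakraborty and Novac \cite{CN}. They prove non-uniqueness for several other full factors, such as the amplifications of $L(\F_\infty\times\F_\infty)$ and $(L(\F_\infty)\otimes L^\infty[0,1])\ast L(\F_\infty)$. McDuff examples go back to \cite{houdayer2}.

We answer both questions in the negative. Throughout, $G$ denotes either $\R$ with its usual topology, or a nonzero countable subgroup of $\R$ with the discrete topology.

\begin{df}
A continuous action $\theta$ of $G$ on a semifinite von Neumann algebra $(N,\Tr)$ is \emph{trace-scaling} if $\Tr\circ\theta_s=e^{-s}\Tr$ for all $s\in G$. Given another action $\Theta$ on $\cN$, a homomorphism $\pi:N\to\cN$ is \emph{outer equivariant} if for each $s\in G$ there is a unitary $u_s\in\cN$ with $\Theta_s\pi=\Ad(u_s)\pi\theta_s$. The two actions are \emph{outer conjugate} if there is an outer equivariant isomorphism. No cocycle identity is required.
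\end{df}

Call two sequences $\omega,\omega'\in\T^\N$ \emph{asymptotic} if $|\omega_k-\omega'_k|\to0$.

\begin{theo}\label{main}
There are trace-scaling actions $\theta^\omega$ of $G$ on $N=L(\F_\infty)\otimes B(\ell^2)$, depending continuously on $\omega\in\T^\N$, whose crossed products $M_\omega=N\rtimes_{\theta^\omega}G$ have the following properties.
\begin{enumerate}
\item If $G=\R$, then $M_\omega$ is a type ${\rm III_1}$ factor with continuous core $N$. If $G$ is countable, then $M_\omega$ is a full type ${\rm III}$ factor with $\Sd(M_\omega)=e^G$, and it has an almost periodic state with centralizer $L(\F_\infty)$.
\item No $M_\omega$ is isomorphic to a free Araki-Woods factor.
\item For each $\omega$, the set of $\omega'$ such that $\theta^{\omega'}$ is outer conjugate to $\theta^\omega$ meets only countably many asymptotic classes. This set contains every $\omega'$ with $M_{\omega'}\cong M_\omega$. Hence the $M_\omega$ fall into continuum many isomorphism classes.
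\item The factors $M_\omega$ are not classifiable by countable structures.
\end{enumerate}
\end{theo}

Assertion (4) means that no Borel assignment of a countable structure to each $\omega$ is a complete isomorphism invariant for $M_\omega$. Taking $G=\Z\log\lambda$, we obtain continuum many outer conjugacy classes of automorphisms of $N$ scaling the trace by $\lambda$. The recently announced isomorphism of the free group factors \cite{openai} is not used.

Here is the idea. The factor $N$ is generated by a hyperfinite factor and by free circular white noises living on countably many copies of $G$. The standard action translates the noises. We modify it so that each noise is multiplied by a unitary as it crosses the origin. The noises are grouped into levels $k=0,1,\dots$, and the unitaries of level $k$ encode very long words in the noise of level $k+1$, sampled on both sides of the origin. A conjugacy which is roughly inner on the unitaries of level $k$ must be inner on these samples with far better precision. Equivariance and spectral gap let us compare the two sides of the origin, so the conjugacy is roughly inner on the unitaries of level $k+1$. Thus control on one finite set propagates through infinitely many levels. For $G=\R$, this happens only up to composition with the flow.

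Several tools are borrowed. The standard action is a version of the constructions in \cite{radulescu,DR,shlya98,shlya99}. Spectral gap and the free malleable deformation are used in the spirit of \cite{popa,HR}. Matrix algebras are controlled by quantum expanders coming from property (T), as in \cite{harrow}. The separability argument for (3) follows \cite{connes80,ozawa}. For (4) we use Hjorth's turbulence \cite{hjorth}, which Sasyk and T\"ornquist \cite{ST} brought to the classification of factors.

Section \ref{background} collects the background. In Section \ref{study}, we construct the actions $\theta^\omega$. Section \ref{proof} contains the propagation argument and the proof of Theorem \ref{main}. We close with a remark in Section \ref{remark}.

\section{Conventions and Preliminary Background}\label{background}

Von Neumann algebras have separable predual, and $\N=\{0,1,\dots\}$. The group $G$ carries Lebesgue measure or counting measure. In a semifinite algebra, $\|\cdot\|_2$ refers to the unnormalized trace $\Tr$. For a nonzero projection $e$ of finite trace we put $\widehat e=e/\|e\|_2$. The polar part of $x$ is $\pol(x)$. We write ${}_{\pi'}\cH_\pi$ for the bimodule $\cH$ with its left action composed with $\pi'$ and its right action composed with $\pi$.

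We first recall the uniqueness of the continuous and discrete decompositions.

\begin{theo}[{\cite[Section XII.1]{takesaki}, \cite[Theorem 4.7 and Lemma 4.8]{connes74}}]\label{decomposition}
\leavevmode
\begin{enumerate}
\item If $\theta$ is a trace-scaling flow on a ${\rm II_\infty}$ factor $N$, then $N\rtimes_\theta\R$ is a type ${\rm III_1}$ factor. Any trace-scaling flow with an isomorphic crossed product is conjugate to $\theta$.
\item Let $M$ be a full factor. If an almost periodic weight on $M$ has factorial centralizer, its point spectrum is $\Sd(M)$. Two almost periodic weights of infinite mass with point spectrum in $\Sd(M)$ are unitarily conjugate up to a scalar.
\end{enumerate}
\end{theo}

\begin{rem}\label{outer}
Let $G$ be countable, and let $\theta$ and $\theta'$ be trace-scaling actions on a factor $N$ and on a semifinite algebra $N'$. The dual weight on $N\rtimes G$ is almost periodic, with centralizer $N$ and eigenspaces $Nu_s$, where the $u_s$ are the canonical unitaries. Suppose that $N\rtimes G$ is full and isomorphic to $N'\rtimes G$. By Theorem \ref{decomposition}(2), some isomorphism carries each $Nu_s$ onto $N'u'_s$. So $\theta$ and $\theta'$ are outer conjugate.
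\end{rem}

Next we recall Shlyakhtenko's operator-valued circular systems \cite{shlya99}. Let $B$ be a ${\rm II_\infty}$ factor and $K$ a separable Hilbert space. Give
$$\cK=L^2(B)\otimes K\otimes L^2(B)$$
the outer $B$-bimodule structure. On the full Fock space of $\cK\oplus\overline{\cK}$ over $B$, with creation operators $l(\cdot)$, put
$$c(\zeta)=l(\zeta)+l(\overline\zeta)^*$$
for each left and right bounded vector $\zeta\in\cK$. Let $\Phi(B,K)$ be the von Neumann algebra generated by $B$ and these operators. It is already generated by $B$ and the $c(a\otimes f\otimes b)$, where $f\in K$ and $a,b\in B$ have supports of finite trace.

\begin{prop}\label{circular}
The algebra $\Phi(B,K)$ is a ${\rm II_\infty}$ factor whose trace extends that of $B$. Moreover:
\begin{enumerate}
\item The map $c$ is $B$-bimodular and $\|c(\zeta)\|_2=\|\zeta\|$.
\item Let $(e_{ij})_{i,j\in\N}$ be matrix units in $B$ with $\sum e_{ii}=1$ and $e=e_{00}$ finite. Let $(f_n)$ be an orthonormal basis of $K$. The elements $c(e_{0i}\otimes f_n\otimes e_{j0})/\|e\|_2$ form a standard $\ast$-free circular family in $e\Phi(B,K)e$. This family is free from $eBe$, and together they generate the corner.
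\item $\Phi(B,K_0\oplus K_1)=\Phi(\Phi(B,K_0),K_1)$, compatibly with the maps $c$.
\item Let $\gamma\in\Aut(B)$ satisfy $\Tr\circ\gamma=\mu\Tr$, and let $U$ be a unitary on $\cK$ with $U(a\zeta b)=\gamma(a)U(\zeta)\gamma(b)$. Then $\gamma$ extends to an automorphism of $\Phi(B,K)$ sending $c(\zeta)$ to $\mu^{1/2}c(U\zeta)$.
\end{enumerate}
\end{prop}

These are standard properties of the construction. For (2), the listed vectors generate $\cK$ and span orthogonal copies of the coarse $eBe$-bimodule. Assertion (3) follows from (2). For (4), the $B$-valued moments are determined by the left and right $B$-valued inner products on $\cK$, and $\mu^{1/2}U$ transforms both by $\gamma$. When $U=\mu^{-1}\gamma\otimes u\otimes\gamma$ for a unitary $u$ on $K$, we denote the extension by $\Phi(\gamma,u)$.

We end with the form of spectral gap that we need.

\begin{df}
Let $N$ be a ${\rm II_\infty}$ factor and $e\in N$ a nonzero finite projection. Haar unitaries $b_1,b_2\in eNe$ form a \emph{free pair} if $eNe=W^*(b_1)\ast W^*(b_2)\ast D$ for some $D$. A unital normal embedding $\pi$ of $N$ into a semifinite algebra $(\cN,\Tr)$ is \emph{coarse} if $\Tr\circ\pi$ is semifinite and the $N$-bimodule $L^2(\cN)\ominus L^2(\pi(N))$ is weakly contained in $L^2(N)\otimes L^2(N)$.
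\end{df}

The polar part of a circular element is a Haar unitary free from its modulus \cite{VDN}. So if $f_1,f_2\in K$ are orthonormal, the elements $\pol c(e\otimes f_j\otimes e)$ form a free pair. Call a unitary representation $\varpi$ of $\F_2=\langle b_1,b_2\rangle$ \emph{tempered} if it is weakly contained in the regular one. By Kesten's estimate \cite{kesten}, such a representation satisfies
\begin{equation}\label{kesten}
\|\xi\|\leq2\max_j\|\varpi(b_j)\xi-\xi\|.
\end{equation}

\begin{lem}\label{gap}
Let $\pi,\pi':N\to\cN$ be coarse embeddings, let $\cH={}_{\pi'}L^2(\cN)_\pi$, and let $b_1,b_2\in eNe$ be a free pair. Let $\xi,\eta\in e\cH e$ be unit vectors with $\|b_j\xi-\xi b_j\|\leq t$ and $\|b_j\eta-\eta b_j\|\leq t$ for $j=1,2$. The following estimates hold, where $o(1)$ is bounded by a universal function of $t$ tending to $0$ with $t$.
\begin{enumerate}
\item $\big\||\xi|-\widehat{\pi(e)}\big\|_2=o(1)$ and $\big\||\xi^*|-\widehat{\pi'(e)}\big\|_2=o(1)$. Hence $\|z\xi\|$ and $\|\xi z\|$ both equal $\|z\|_2/\|e\|_2+o(1)$ for $z\in eNe$ with $\|z\|\leq2$.
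\item $|\langle\xi,\eta\rangle|=1-o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $C=W^*(b_1,b_2)$. The conjugation representation of $\F_2$ on $\pi(e)L^2(\cN)\pi(e)\ominus\C\pi(e)$ is the sum of three tempered representations. The first acts on $\ell^2(\F_2\setminus\{1\})$, where the stabilizers are cyclic. The second acts on $L^2(eNe)\ominus L^2(C)$, a multiple of the coarse $C$-bimodule. The third is tempered because $\pi$ is coarse.

Let $\zeta\in e\cH e$ satisfy $\|\zeta\|\leq2$ and $\|b_j\zeta-\zeta b_j\|\leq2t$. By the Powers-St\o rmer inequality, $|\zeta|$ is within $o(1)$ of $|b_j\zeta b_j^*|=\pi(b_j)|\zeta|\pi(b_j)^*$. So \eqref{kesten} gives
\begin{equation}\label{modulus}
\big\||\zeta|-\|\zeta\|\,\widehat{\pi(e)}\big\|_2=o(1).
\end{equation}
The same argument applies to $\zeta^*$ and $\pi'$. This proves (1).

Apply \eqref{modulus} to the four vectors $\xi+{\rm i}^m\eta$, take squares and polarize. We get $\|\xi^*\eta\|_1=|\langle\xi,\eta\rangle|+o(1)$. On the other hand, by (1),
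$$\|\xi^*\eta\|_1=\big\||\xi^*||\eta^*|\big\|_1\geq\Tr(|\xi^*||\eta^*|)=1-o(1).$$
This proves (2).
\end{proof}

\section{Study of a Family of Trace-Scaling Actions}\label{study}

\begin{nota}\label{base}
Let $R$ be the hyperfinite ${\rm II_\infty}$ factor. We fix a trace-scaling flow $\rho$ on $R$ together with:
\begin{enumerate}
\item[$-$] a unital copy of $L^\infty(\R)$ in $R$, with $\Tr(f)=\int f(r)e^{-r}\,dr$ and $\rho_s(1_J)=1_{J+s}$ for Borel sets $J$;
\item[$-$] for every power $n$ of $2$, isometries $S_0,\dots,S_{n-1}\in R$ fixed by $\rho$, with $\sum_jS_jS_j^*=1$ and $S_j1_J=1_{J-\log n}S_j$.
\end{enumerate}
To obtain these, take the weak closure of the Cuntz algebra $\mathcal O_2$ in its gauge KMS state, tensor it with the injective ${\rm III_1}$ factor, and form the continuous core with respect to a product state. The $S_j$ are the words of length $\log_2n$ in the two Cuntz isometries. For $\ell\in\R$, we put $p_\ell=1_{[\ell,\ell+1[}\in R$.
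\end{nota}

Let $d$ be the integer provided by Lemma \ref{packing} below. It is one more than the size of a fixed finite generating set of ${\rm SL}_3(\Z)$. Put
$$I=\N\times\{1,\dots,d+3\},\qquad X=G\times I,\qquad N=\Phi(R,L^2(X)).$$
The \emph{level} of $(k,i)\in I$ is $k$. We write $I_k$, $I_{\leq k}$ and $I_{>k}$ for the corresponding sets of indices. By Proposition \ref{circular}(2) and \cite{dykema93},
$$p_0Np_0\cong p_0Rp_0\ast L(\F_\infty)\cong L(\F_\infty),\qquad\text{so}\qquad N\cong L(\F_\infty)\otimes B(\ell^2).$$

We denote points of $X$ by $(y,\iota)$. The group $G$ translates $y$, and this gives unitaries $\lambda_s$ on $L^2(X)$. The \emph{standard action} is $\theta^0_s=\Phi(\rho_s,\lambda_s)$, for $s\in G$. We also extend $\rho$ to $N$ by $\rho_r=\Phi(\rho_r,1)$, for $r\in\R$. These two trace-scaling actions commute. For a Borel set $Y\subset X$ and for $a\geq0$, put
$$N[Y]=\Phi(R,L^2(Y)),\qquad N_a=N[\{(y,\iota):|y|>a\}].$$

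Let $W$ be a Borel map from $Y$ to the unitary group of $B=N[X\setminus Y]$. Write $N=\Phi(B,L^2(Y))$, and identify the underlying bimodule with $L^2(Y;L^2(B)\otimes L^2(B))$. Proposition \ref{circular}(4) gives a trace-preserving automorphism $\beta_W$ of $N$ which is the identity on $B$ and satisfies
$$\beta_W\big(c(a\otimes f\otimes b)\big)=c\big(x\mapsto f(x)\,aW(x)\otimes b\big),\qquad f\in L^2(Y).$$
In other words, $\beta_W$ multiplies the noise at $x\in Y$ on the left by $W(x)$. Three rules follow by evaluating on generators.
\begin{enumerate}
\item[(R1)] If $Y=Y_1\sqcup Y_2$, then $\beta_W=\beta_{W|Y_1}\beta_{W|Y_2}$.
\item[(R2)] Suppose that $\gamma\in\Aut(N)$ agrees with $\theta^0_s$ on $N[Y]$ and maps $N[X\setminus Y]$ onto $N[X\setminus(Y+s)]$. Then $\gamma\beta_W\gamma^{-1}=\beta_{W'}$, where $W'(x+s)=\gamma(W(x))$.
\item[(R3)] For two maps $W,W'$ on $Y$,
$$\big\|(\beta_W-\beta_{W'})(c(a\otimes f\otimes b))\big\|_2^2=\|b\|_2^2\int_Y|f(x)|^2\,\|a(W(x)-W'(x))\|_2^2\,dx.$$
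So pointwise strong convergence of $W$ implies convergence of $\beta_W$ in $\Aut(N)$.
\end{enumerate}

Fix $T\in G$ with $T\geq1$.

\begin{prop}\label{action}
Let $V=(V_\iota)_{\iota\in I}$ be any family of unitaries in $N_{3T}$. For $s\in G\cap[0,T]$, let $\beta_s$ be the automorphism associated with
$$W(y,\iota)=\theta^0_y(V_\iota),\qquad 0\leq y<s.$$
There is a unique trace-scaling action $\theta^V$ of $G$ on $N$ such that $\theta^V_s=\beta_s\theta^0_s$ for $s\in G\cap[0,T]$. For all $s\geq0$ in $G$,
\begin{equation}\label{away}
\theta^V_s=\theta^0_s\quad\text{on }N[\{(y,\iota):y\notin[-s,0[\,\}].
\end{equation}
In particular, $\theta^V_s=\theta^0_s$ on $N_a$ whenever $|s|\leq a$.
\end{prop}

\begin{proof}
The values of $W$ lie in $N_{2T}$, so $\beta_s$ is well defined. Let $s,t\geq0$ with $s+t\leq T$. By (R2), $\theta^0_s\beta_t\theta^0_{-s}$ is the automorphism associated with $\theta^0_y(V_\iota)$ on $s\leq y<s+t$. By (R1), $\theta^V_s\theta^V_t=\theta^V_{s+t}$.

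For any $s\geq0$ in $G$, choose $0=s_0\leq\cdots\leq s_n=s$ in $G$ with steps at most $T$, and put $\theta^V_s=\theta^V_{s_1-s_0}\cdots\theta^V_{s_n-s_{n-1}}$. Passing to a common refinement shows that this does not depend on the subdivision. We obtain a homomorphism on the positive cone of $G$, hence on $G$. It is trace-scaling, and it is continuous by (R3).

For $s\leq T$, formula \eqref{away} holds because $\beta_s$ fixes the noise outside $[0,s[$. The general case follows by subdividing. Taking inverses gives the last assertion for negative $s$.
\end{proof}

It remains to choose $V$. For this we need a measure of almost centrality.

\begin{df}
Let $e\in N$ be a nonzero finite projection, $F$ a finite tuple of contractions in $eNe$, and $\cH$ an $N$-bimodule. The \emph{energy} of $F$ in $\cH$ is
$$E(F,\cH)=\inf\Big\{\sum_{z\in F}\big(1-\re\langle z\xi z^*,\xi\rangle\big):\xi\in e\cH e,\ \|\xi\|=1\Big\},$$
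with $\inf\emptyset=+\infty$. The projection $e$ is regarded as part of the data.
\end{df}

Each term is nonnegative, and it equals $\frac12\|z\xi-\xi z\|^2$ when $z$ is unitary in $eNe$. The energy does not change when $F$ is conjugated by a partial isometry with initial projection $e$.

The next lemma trades an arbitrary tuple and an arbitrary precision for $d$ unitaries and a fixed precision. The price is a larger corner.

\begin{lem}\label{packing}
There are universal constants $d\in\N$ and $\kappa>0$ with the following property. Let $P\in R$ be a nonzero finite projection, $F$ a finite tuple of unitaries in $PNP$, and $\eps>0$. Then there are a finite projection $q\in R$ and a $d$-tuple $w$ of unitaries in $qW^*(R,F)q$ such that, for every $N$-bimodule $\cH$,
$$E(w,\cH)<\kappa\quad\Longrightarrow\quad E(F,\cH)<\eps.$$
\end{lem}

\begin{proof}
Fix generators $a_1,\dots,a_{d-1}$ of ${\rm SL}_3(\Z)$. By property (T) \cite{BHV}, there is $C>0$ such that in every unitary representation
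$$\|\xi-\xi_0\|\leq C\max_i\|a_i\xi-\xi\|,$$
where $\xi_0$ is the invariant component of $\xi$. Choose $\kappa$ with $(2C+1)\sqrt{2\kappa}\leq1/4$.

Write $F=(z_1,\dots,z_m)$. Consider the alphabet of $4m$ letters formed by the $z_i$, the $z_i^*$ and $2m$ copies of $P$. We may assume $\eps<1$. Choose $j$ with $(1-\eps/2m)^j\leq1/2$. The group ${\rm SL}_3(\Z)$ acts doubly transitively on the projective plane over every finite prime field. So it has an irreducible unitary representation of some finite dimension $n\geq(4m)^j$.

Using matrix units in $R$, find $q\in R$ with $qNq=M_n(\C)\otimes PNP$. For $i<d$, let $w_i\in M_n(\C)\otimes P$ be the image of $a_i$. Let $w_d$ be diagonal. At least half of its diagonal is filled with complete copies of the list of all $(4m)^j$ words of length $j$, and the remaining entries equal $P$.

Suppose that $E(w,\cH)<\kappa$, with witness $\xi\in q\cH q=L^2(M_n(\C))\otimes P\cH P$. Let $\xi_0$ be its invariant component for the conjugation action of ${\rm SL}_3(\Z)$. Then
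\begin{equation}\label{small}
\|\xi_0\|\geq3/4,\qquad\|w_d\xi_0w_d^*-\xi_0\|\leq1/4.
\end{equation}
By irreducibility, $\xi_0=1\otimes\eta$ for some $\eta\in P\cH P$.

Let $A$ be the average, over the alphabet, of the conjugation operators on $P\cH P$. Then $0\leq A\leq1$ and $1-A=\frac1{2m}\sum_i\re(1-\Ad z_i)$. If $E(F,\cH)\geq\eps$, it follows that $A^j\leq1/2$. Since $A^j$ is the average over all words of length $j$, we get
$$\re\langle w_d\xi_0w_d^*,\xi_0\rangle\leq\tfrac34\|\xi_0\|^2.$$
Hence $\|w_d\xi_0w_d^*-\xi_0\|\geq\|\xi_0\|/\sqrt2$, which contradicts \eqref{small}.
\end{proof}

\begin{nota}\label{constants}
Put $\kappa_1=\kappa/8d$. Choose $0<\kappa_0\leq\kappa_1$ with the following property. If $x,x'$ lie in a ${\rm II_1}$ factor $(Q,\tau)$ and have the moduli distribution of a standard circular element, then
\begin{equation}\label{polar}
\|x-x'\|_{2,\tau}\leq5\kappa_0\quad\Longrightarrow\quad\|\pol(x)-\pol(x')\|_{2,\tau}\leq\kappa_1.
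\end{equation}
Such a constant exists by the Powers-St\o rmer inequality, because
$$\big\|(\pol(x)-\pol(x'))|x|\big\|_{2,\tau}\leq\|x-x'\|_{2,\tau}+\big\||x|-|x'|\big\|_{2,\tau}$$
and the distribution of $|x|$ is fixed and has no atom at $0$.

If $G=\R$, choose $\delta\in\,]0,1[$ such that
\begin{equation}\label{delta}
\|\rho_y(p_\ell)-p_\ell\|_2\leq\kappa_0\|p_\ell\|_2\qquad(0\leq y\leq\delta).
\end{equation}
This condition does not depend on $\ell$. If $G$ is countable, put $\delta=0$. In both cases, let $g\in L^2(G)$ be the normalized indicator function of $[0,\delta]$.
\end{nota}

When $G=\R$, the unitaries of Lemma \ref{packing} may move arbitrarily fast under the flow. The next proposition replaces them by unitaries that are almost constant during the fixed time $\delta$.

\begin{prop}\label{slow}
Let $P$, $F$ and $\eps$ be as in Lemma \ref{packing}. Let $B$ be the von Neumann algebra generated by $R$ and the $\theta^0_s(F)$, for $s\in G\cap[-1,1]$. There are $\ell\in\R$, a $d$-tuple $v$ of unitaries in $p_\ell Bp_\ell$, and a $d$-tuple $\widetilde v$ of contractions in $p_\ell Bp_\ell$ such that:
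\begin{enumerate}
\item $\|v_i-\widetilde v_i\|_2\leq\kappa_0\|p_\ell\|_2$;
\item $\|\theta^0_y(v_i)-v_i\|_2\leq4\kappa_0\|p_\ell\|_2$ for $0\leq y\leq\delta$;
\item for every $N$-bimodule $\cH$ with $E(\widetilde v,\cH)<\kappa$, there are $s,t\in G\cap[-1,1]$ with $E(F,{}_{\theta^0_s}\cH_{\theta^0_t})<\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $q$ and $w$ from Lemma \ref{packing}. After conjugating by a partial isometry in $R$, we may replace $q$ by any projection of $R$ with the same trace. If $G$ is countable, we arrange $q=p_\ell$ and take $v=\widetilde v=w$. From now on, $G=\R$.

{\bf Step (1)}. \emph{An averaging map.} Fix $h\in\,]0,1[$ with $5h<\kappa_0^2$. Arrange that $q=1_J$, where $J=[r_0,r_0+h[$. Let $n$ be a large power of $2$, and put $\ell=r_0-\log n$ and $p=p_\ell$. Define
$$\chi_j(r)=h^{-1/2}e^{2\pi{\rm i}jr/h}\,1_J(r),\qquad a=\sum_{j=0}^{n-1}S_j\chi_j\in1_{[\ell,\ell+h[}\,R\,q.$$
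The $\chi_j$ are orthonormal for Lebesgue measure. With $D_n(s)=\sum_{j=0}^{n-1}e^{-2\pi{\rm i}js/h}$, we therefore have
\begin{equation}\label{kernel}
\int_\R\rho_s(aa^*)\,ds=1,\qquad a^*\rho_s(a)=h^{-1}D_n(s)\,q\rho_s(q).
\end{equation}
So
$$\Psi(x)=\int_\R\theta^0_s(axa^*)\,ds$$
defines a unital completely positive map from $qNq$ to the fixed points of $\theta^0$. Put $z_i=\Psi(w_i)$ and $\widetilde v_i=pz_ip$. Since $p\rho_s(a)=0$ unless $-h<s<1$, the contractions $\widetilde v_i$ belong to $pBp$.

{\bf Step (2)}. \emph{The $\widetilde v_i$ are almost unitary.} We drop the index $i$, and in this step $o(1)$ refers to $n\to\infty$. By \eqref{kernel}, $a^*a=(n/h)q$. Hence $e=(h/n)aa^*$ is a projection with $\Tr(e)=\Tr(q)$, and $u=(h/n)awa^*$ is a unitary in $eNe$. Again by \eqref{kernel},
$$\Tr(u^*z)=\int_{-h}^h\frac{|D_n(s)|^2}{nh}\,\Tr(w^*\theta^0_s(w))\,ds.$$
The function $s\mapsto\Tr(w^*\theta^0_s(w))$ is continuous and vanishes at $\pm h$. By Fej\'er's theorem, the integral tends to its value $\Tr(q)$ at $0$. Since $|\Tr(u^*z)|\leq\|e\|_2\|ze\|_2$, we obtain
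$$\Tr(e(1-z^*z))=o(1)\Tr(e).$$

The element $z$ is $\theta^0$-invariant. So the same identity, with the same $o(1)$, holds for every $\rho_s(e)$ in place of $e$, and then for $b=\int_{-1}^1\rho_s(aa^*)\,ds$. We have $0\leq b\leq1$ and $bp=p$. Therefore $p\leq b\leq1_{[\ell-1,\ell+2[}$, and $\Tr(b)\leq5\Tr(p)$. It follows that
$$\Tr(p(1-z^*z))=o(1)\Tr(p).$$
The left support of $(1-p)zp$ lies under the indicator function of $[\ell-h,\ell[\,\cup\,[\ell+1,\ell+1+h[$, whose trace is at most $5h\Tr(p)$. Thus, for $n$ large and for all $d$ indices,
$$\Tr(p-\widetilde v^*\widetilde v)\leq(5h+o(1))\Tr(p)\leq\kappa_0^2\Tr(p).$$
Write $\widetilde v=v|\widetilde v|$ with $v$ unitary in the finite algebra $pBp$. Then (1) holds. As $\theta^0_y(\widetilde v)=\rho_y(p)z\rho_y(p)$, assertion (2) follows from (1) and \eqref{delta}.

{\bf Step (3)}. \emph{The energy estimate.} Let $\xi\in p\cH p$ be a unit vector witnessing $E(\widetilde v,\cH)<\kappa$. Put
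$$\xi_{s,t}=\rho_s(a)^*\,\xi\,\rho_t(a)\in\rho_s(q)\cH\rho_t(q).$$
This vector vanishes unless $s,t\in[-1,1]$. By \eqref{kernel} and the definition of $\Psi$,
$$\iint\|\xi_{s,t}\|^2\,ds\,dt=1,\qquad\iint\langle\theta^0_s(w_i)\xi_{s,t}\theta^0_t(w_i)^*,\xi_{s,t}\rangle\,ds\,dt=\langle\widetilde v_i\xi\widetilde v_i^*,\xi\rangle.$$
So for some $(s,t)$, the vector $\xi_{s,t}$ is nonzero and its normalization witnesses $E(w,{}_{\theta^0_s}\cH_{\theta^0_t})<\kappa$. Lemma \ref{packing}, applied to this twisted bimodule, gives (3).
\end{proof}

We can now define the family. Put $L=5T$, and let $g_{k,i}\in L^2(X)$ be the copy of $g$ on $G\times\{(k,i)\}$. Given $k\in\N$ and $\ell\in\R$, set
\begin{align*}
x_{k,i}&=\pol c(p_\ell\otimes g_{k,i}\otimes p_\ell),& x^\pm_{k,i}&=\theta^0_{\pm L}(x_{k,i})\quad(1\leq i\leq d+3),\\
P_k&=p_{\ell+L}+p_{\ell-L},& b_{k,j}&=\pol c(P_k\otimes\lambda_Lg_{k,j}\otimes P_k)\quad(j=1,2).
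\end{align*}
Let $F_k(\ell)$ be the tuple of unitaries in $P_kNP_k$ consisting of the free pair $b_{k,1},b_{k,2}$ and of all the elements $x^+_{k,i}+x^-_{k,i}$ and $x^+_{k,i}-x^-_{k,i}$. It involves only $R$ and the noise of level $k$ in the region $|y|>4T$. Moreover, $\rho_r(F_k(\ell))=F_k(\ell+r)$.

Put $\eps_k=2^{-k}\eps_0$, where $\eps_0>0$ depends only on $T$, $d$ and $\kappa$, and is specified in the proof of Proposition \ref{rigid}. For each $k$, apply Proposition \ref{slow} to $F_{k+1}(0)$ and $\eps_{k+1}$, and call $m_k$ the resulting value of $\ell$. Define
$$\ell_0=0,\qquad\ell_{k+1}=\ell_k-m_k,\qquad F_k=F_k(\ell_k).$$
From now on, $x_{k,i}$, $x^\pm_{k,i}$, $P_k$ and $b_{k,j}$ are taken with $\ell=\ell_k$.

The flow $\rho$ commutes with $\theta^0$, so the conclusions of Proposition \ref{slow} are covariant under $\rho$. Applying $\rho_{\ell_{k+1}}$, we get tuples $v_k$ and $\widetilde v_k$ in $p_{\ell_k}Np_{\ell_k}$ which satisfy these conclusions for $F_{k+1}$ and $\eps_{k+1}$. They involve only $R$ and the noise of level $k+1$ in the region $|y|>3T$.

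\begin{df}
For $\omega\in\T^\N$, let $\theta^\omega$ be the action of Proposition \ref{action} associated with
$$V_{k,i}=v_{k,i}+1-p_{\ell_k}\ \ (i\leq d),\qquad V_{k,d+1}=V_{k,d+2}=1,\qquad V_{k,d+3}=\omega_k1.$$
\end{df}

The tuples $F_k$, $v_k$ and $\widetilde v_k$ do not depend on $\omega$. By (R3), $\omega\mapsto\theta^\omega_s$ is continuous for each $s$. The unitaries of level $k$ can be read off by moving the two halves of $F_k$ to the origin.

\begin{lem}\label{read}
For all $k$ and $i$, we have $\theta^\omega_{-L}(x^+_{k,i})=x_{k,i}$. Moreover,
\begin{align*}
\theta^\omega_L(x^-_{k,i})&=V_{k,i}\,x_{k,i}&&(i>d),\\
\|\theta^\omega_L(x^-_{k,i})-v_{k,i}\,x_{k,i}\|_2&\leq\kappa_1\|p_{\ell_k}\|_2&&(i\leq d).
\end{align*}
\end{lem}

\begin{proof}
The function $g$ is supported in $[0,\delta]\subset[0,T[$. So \eqref{away} gives $\theta^\omega_L(x_{k,i})=x^+_{k,i}$ and $\theta^\omega_{4T}(x^-_{k,i})=\theta^0_{4T}(x^-_{k,i})$. Hence $\theta^\omega_L(x^-_{k,i})=\beta_T(x_{k,i})$. This settles the case $i>d$, where $V_{k,i}$ is scalar.

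Let $i\leq d$. Put $p=p_{\ell_k}$, $v=v_{k,i}$ and $x=c(p\otimes g_{k,i}\otimes p)/\|p\|_2$. For $0\leq y\leq\delta$, Proposition \ref{slow}(2) and \eqref{delta} give
$$\|p\,\theta^0_y(V_{k,i})-v\|_2\leq\|\theta^0_y(v)-v\|_2+\|\rho_y(p)-p\|_2\leq5\kappa_0\|p\|_2.$$
Since $vx=c(v\otimes g_{k,i}\otimes p)/\|p\|_2$, it follows that $\|\beta_T(x)-vx\|_2\leq5\kappa_0\|p\|_2$. Now apply \eqref{polar} in $pNp$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

The heart of the proof is the following propagation property.

\begin{prop}\label{rigid}
Let $\Theta$ be a trace-scaling action of $G$ on a semifinite algebra $\cN$. Let $\pi,\pi':N\to\cN$ be coarse embeddings which are outer equivariant for $\theta=\theta^\omega$ and $\theta'=\theta^{\omega'}$ respectively. Assume that
\begin{equation}\label{start}
E\big(F_0,{}_{\pi'}L^2(\cN)_\pi\big)<\eps_0.
\end{equation}
Then $\omega$ and $\omega'$ are asymptotic. Moreover, for every $k$ there are $s_k,t_k\in G$ such that
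\begin{equation}\label{induction}
E\big(F_k,{}_{\pi'\theta'_{s_k}}L^2(\cN)_{\pi\theta_{t_k}}\big)<\eps_k.
\end{equation}
\end{prop}

\begin{proof}
We prove \eqref{induction} by induction, starting from $s_0=t_0=0$. Assume it for $k$, and let $\cH$ be the bimodule appearing there. The embeddings $\pi'\theta'_{s_k}$ and $\pi\theta_{t_k}$ are still coarse and outer equivariant. Thus Lemma \ref{gap} applies to $\cH$. Also, for suitable unitaries $u,u'\in\cN$, the formula $U\zeta=e^{L/2}u'^*\Theta_L(\zeta)u$ defines a unitary on $\cH$ with
\begin{equation}\label{covariance}
U(a\zeta b)=\theta'_L(a)\,U(\zeta)\,\theta_L(b),\qquad a,b\in N.
\end{equation}

Below, $o(1)$ is bounded by a function of $\eps_k$ which tends to $0$ with $\eps_k$ and depends only on $T$ and $d$. In particular, this function does not depend on the unitaries $V_\iota$. We write $\zeta\approx\zeta'$ for $\|\zeta-\zeta'\|=o(1)$. We drop the index $k$ from the elements $x_{k,i}$, $x^\pm_{k,i}$ and $\widetilde v_{k,i}$, and put $p=p_{\ell_k}$ and $p^\pm=p_{\ell_k\pm L}$.

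{\bf Step (1)}. \emph{Separating the two sides of the origin.} Take a unit vector $\xi\in P_k\cH P_k$ witnessing \eqref{induction}. It almost commutes with the entries of $F_k$ and with their adjoints. So it almost commutes with $x_i^\pm$, with $(x_i^\pm)^*$ and with $p^\pm$. Since $F_k$ contains a free pair, Lemma \ref{gap}(1) gives
$$\|\xi p^\pm\|^2=\frac{\Tr(p^\pm)}{\Tr(P_k)}+o(1)\geq\frac1{1+e^{2L}}-o(1).$$
Hence the normalizations $\xi^\pm$ of $p^\pm\xi p^\pm$ satisfy $x_i^\pm\xi^\pm\approx\xi^\pm x_i^\pm$.

{\bf Step (2)}. \emph{Bringing them together.} Put $\eta=U^{-1}\xi^+$ and $\eta'=U\xi^-$. Both are unit vectors in $p\cH p$. Put also $z_i=\theta_L(x_i^-)$ and $z_i'=\theta'_L(x_i^-)$, which are unitaries in $pNp$. By \eqref{covariance} and Lemma \ref{read},
$$x_i\eta\approx\eta x_i,\qquad z_i'\eta'\approx\eta'z_i\qquad(1\leq i\leq d+3).$$
For $i=d+1,d+2$, we have $z_i=z_i'=x_i$. So both $\eta$ and $\eta'$ almost commute with the free pair $x_{d+1},x_{d+2}$. By Lemma \ref{gap}(2), $\eta'$ is within $o(1)$ of a unimodular multiple of $\eta$. Therefore $z_i'\eta\approx\eta z_i$ for all $i$, and
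\begin{equation}\label{together}
(z_i'x_i^*)\,\eta\,(z_ix_i^*)^*\approx\eta\qquad(1\leq i\leq d+3).
\end{equation}

{\bf Step (3)}. \emph{Passing to the next level.} For $i=d+3$, relation \eqref{together} says that
\begin{equation}\label{phase}
|\omega_k-\omega'_k|=o(1).
\end{equation}
Let $i\leq d$. By Lemma \ref{read} and Proposition \ref{slow}(1), both $z_ix_i^*$ and $z_i'x_i^*$ are within $2\kappa_1\|p\|_2$ of $\widetilde v_i$ in $\|\cdot\|_2$. Lemma \ref{gap}(1), applied to $\eta$, turns \eqref{together} into
$$\|\widetilde v_i\eta\widetilde v_i^*-\eta\|\leq4\kappa_1+o(1).$$
Summing over $i\leq d$, we find
$$E(\widetilde v_k,\cH)\leq\kappa/2+o(1).$$
We choose $\eps_0$ so that, whenever $\eps_k\leq\eps_0$, the vectors $p^\pm\xi p^\pm$ of Step (1) are nonzero and this last $o(1)$ is less than $\kappa/2$. This choice depends only on $T$, $d$ and $\kappa$.

Proposition \ref{slow}(3) now provides $s,t\in G\cap[-1,1]$ with $E(F_{k+1},{}_{\theta^0_s}\cH_{\theta^0_t})<\eps_{k+1}$. The tuple $F_{k+1}$ lies in $N_{4T}$, where $\theta^0_s=\theta'_s$ and $\theta^0_t=\theta_t$. So \eqref{induction} holds for $k+1$, with $s_{k+1}=s_k+s$ and $t_{k+1}=t_k+t$.

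This completes the induction. Since $\eps_k\to0$, estimate \eqref{phase} shows that $\omega$ and $\omega'$ are asymptotic.
\end{proof}

\begin{rem}\label{near}
Given $\pi$, condition \eqref{start} holds as soon as $\|\pi'(z)-\pi(z)\|_2$ is small enough for all $z\in F_0$. Indeed, $\pi'(P_0)$ is then close to $\pi(P_0)$, and the normalization of $\pi'(P_0)\pi(P_0)$ is a witness.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}(1)]
For $G=\R$, this is Theorem \ref{decomposition}(1) together with Takesaki duality. Let $G$ be countable. A trace-scaling action on a factor is outer, so $M_\omega$ is a factor. It is of type ${\rm III}$, because the dual weight is not tracial and has factorial centralizer. Put $p=p_0$, so that $M_\omega\cong pM_\omega p$. The dual weight gives an almost periodic state $\varphi$ on this corner, with centralizer $pNp\cong L(\F_\infty)$. Its eigenspace decomposition is
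$$L^2(pM_\omega p,\varphi)=\bigoplus_{s\in G}pL^2(N)\rho_s(p)\,u_s,$$
so its point spectrum is $e^G$.

We check fullness. Let $b_j=x_{0,d+j}$ for $j=1,2$, and $C=W^*(b_1,b_2)$. Let $B=N[X\setminus Y]$, where $Y$ consists of the two points $(0,(0,d+j))$. Then $N=\Phi(B,\C^2)$, so $pNp=C\ast D$ with $pBp\subset D$. Hence the $C$-$B$-bimodule $pL^2(N)$ is contained in a multiple of the coarse one. For $s\neq0$ we have $\theta^\omega_s(C)=\theta^0_s(C)\subset B$. So conjugation by $b_1,b_2$ is tempered on the summand of index $s$. It is also tempered on $L^2(pNp)\ominus\C p$, as in the proof of Lemma \ref{gap}. By \eqref{kesten},
$$\|x-\varphi(x)p\|_\varphi\leq2\max_j\|xb_j-b_jx\|_\varphi,\qquad x\in pM_\omega p.$$
Thus centralizing sequences are trivial, and $M_\omega$ is full \cite{connes74}. Theorem \ref{decomposition}(2) gives $\Sd(M_\omega)=e^G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
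Suppose that $M_\omega\cong M=\Gamma(H_\R,U_t)''$. If $G$ is countable, then $M$ has an almost periodic state. By Shlyakhtenko's results \cite{shlya97,shlya2004}, the free quasi-free state is then almost periodic with point spectrum $\Sd(M)=e^G$. So in all cases, the modular groups of the free quasi-free states define actions of the dual group $\widehat G$ on $M$ and on
$$M\ast M=\Gamma(H_\R\oplus H_\R,U_t\oplus U_t)''.$$
Put $\cN=(M\ast M)\rtimes\widehat G$. Then $\cN=\cN_1\ast_A\cN_2$, where $\cN_1$ and $\cN_2$ are copies of $M\rtimes\widehat G$ and $A=L(\widehat G)$. The canonical trace on $\cN$ is semifinite on $A$, and the dual action $\Theta$ of $G$ is trace-scaling. Rotating $H_\R\oplus H_\R$ gives a trace-preserving flow $(\alpha_t)$ on $\cN$, commuting with $\Theta$, such that $\alpha_1(\cN_1)=\cN_2$.

The decomposition into reduced words gives $A$-bimodules $\cK$ and $\cK'$ with
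\begin{align*}
L^2(\cN)\ominus L^2(\cN_1)&\cong L^2(\cN_1)\otimes_A\cK\otimes_AL^2(\cN_1),\\
{}_{\cN_2}L^2(\cN)_{\cN_1}&\cong L^2(\cN_2)\otimes_A\cK'\otimes_AL^2(\cN_1).
\end{align*}
Since $A$ is abelian, both are weakly contained in coarse bimodules (compare \cite{HR}).

By duality, $\cN_1\rtimes G\cong M$. Theorem \ref{decomposition} and Remark \ref{outer} provide an isomorphism $\pi:N\to\cN_1$ which is outer equivariant for $\theta^\omega$. As a map into $\cN$, it is coarse. By Remark \ref{near}, we can fix an integer $n$ so large that Proposition \ref{rigid} applies to $\pi$ and $\pi'=\alpha_{1/n}\pi$.

Let $s_k,t_k$ be as in \eqref{induction}. We now let $k\to\infty$, with $n$ fixed, and suppress the index $k$ in the notation
$$\gamma=\alpha_{1/n}\Theta_{s_k-t_k},\qquad e=\pi\theta^\omega_{t_k}(P_k),\qquad b_j=\pi\theta^\omega_{t_k}(b_{k,j}).$$
The embeddings $\pi'\theta^\omega_{s_k}$ and $\gamma\pi\theta^\omega_{t_k}$ are unitarily conjugate. So there are unit vectors $\xi\in\gamma(e)L^2(\cN)e$ with $\|\gamma(b_j)\xi-\xi b_j\|\to0$.

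Let $u=\pol(\xi)$. By Lemma \ref{gap}(1), $\xi$ is within $o(1)$ of both $u/\|e\|_2$ and $u/\|\gamma(e)\|_2$. Hence the ratios of $\|u\|_2$, $\|e\|_2$ and $\|\gamma(e)\|_2$ tend to $1$. In particular $s_k-t_k\to0$, and
$$\|\gamma(b_j)-ub_ju^*\|_2=o(\|e\|_2).$$
Iterate this estimate $n$ times. The contraction $w=\gamma^{n-1}(u)\cdots\gamma(u)u\in\gamma^n(e)\cN e$ satisfies
$$\|\gamma^n(b_j)-wb_jw^*\|_2=o(\|e\|_2).$$
It follows that $\langle\gamma^n(b_j)wb_j^*,w\rangle=(1+o(1))\|e\|_2^2$, while $\|w\|_2\leq\|e\|_2$. So $w/\|w\|_2$ is almost invariant for the representation of $\F_2$ on $\gamma^n(e)L^2(\cN)e$ given by $\zeta\mapsto\gamma^n(b_j)\zeta b_j^*$. But $b_j\in\cN_1$ and $\gamma^n(b_j)\in\cN_2$, so this representation is tempered. For large $k$, this contradicts \eqref{kesten}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Fix an action $\Theta$ of the family. Let $\mathcal C$ be the set of $\omega$ such that $\theta^\omega$ is outer conjugate to $\Theta$. For $\omega\in\mathcal C$, choose an outer equivariant isomorphism $\pi_\omega:(N,\theta^\omega)\to(N,\Theta)$. Being surjective, it is coarse.

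The tuples $\pi_\omega(F_0)$ lie in a finite power of the separable space $L^2(N)$. So there is a countable set $\mathcal D\subset\mathcal C$ whose tuples are dense among them. By Remark \ref{near} and Proposition \ref{rigid}, every element of $\mathcal C$ is asymptotic to an element of $\mathcal D$.

By assertion (1), Theorem \ref{decomposition} and Remark \ref{outer}, isomorphic factors $M_\omega$ come from outer conjugate actions. Finally, distinct constant sequences are not asymptotic. So each isomorphism class contains only countably many of the factors $M_{(z,z,\dots)}$, $z\in\T$, and there are continuum many classes.
\end{proof}

For the last assertion, we show that finitely many levels can always be undone.

\begin{lem}\label{finite}
For $k\in\N$, let $\theta^{\omega,k}$ be the action obtained by replacing all the $V_\iota$ of level less than $k$ by $1$. It depends only on $(\omega_j)_{j\geq k}$. There is a continuous map $\omega\mapsto\phi_k(\omega)\in\Aut(N)$, also depending only on $(\omega_j)_{j\geq k}$, such that
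$$\theta^{\omega,k}_s=\phi_k(\omega)\,\theta^{\omega,k+1}_s\,\phi_k(\omega)^{-1},\qquad s\in G.$$
\end{lem}

\begin{proof}
Write $\theta=\theta^{\omega,k+1}$. It agrees with $\theta^0$ on $N[G\times I_{\leq k}]$. It preserves $N[G\times I_{>k}]$, because this algebra contains all the $V_\iota$ of level at least $k$. Define
$$W(y,\iota)=\theta_y(V_\iota)\quad\text{on}\quad Y=\{y\geq0\}\times I_k,$$
and put $\phi_k(\omega)=\beta_W$. This is continuous in $\omega$ by (R3). Let $s\in G\cap[0,T]$. By (R2), $\theta_s\beta_W\theta_s^{-1}=\beta_{W|Y+s}$. By (R1),
$$\beta_W\theta_s\beta_W^{-1}=\beta_{W|Y\setminus(Y+s)}\,\theta_s.$$
On $Y\setminus(Y+s)$ we have $W(y,\iota)=\theta^0_y(V_\iota)$. So the right-hand side is $\theta^{\omega,k}_s$. These values of $s$ generate $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Put $\psi_k=\phi_0\cdots\phi_{k-1}$. For $\omega,z\in\T^\N$, let $\omega^{(k)}$ have coordinates $z_j\omega_j$ for $j<k$ and $\omega_j$ for $j\geq k$. By Lemma \ref{finite},
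$$\gamma_k(\omega,z)=\psi_k(\omega^{(k)})\,\psi_k(\omega)^{-1}$$
conjugates $\theta^\omega$ to $\theta^{\omega^{(k)}}$, and $\gamma_{k+1}(\omega,z)=\gamma_k(\omega,z)$ when $z_k=1$. Each $\gamma_k$ is continuous on the compact space $\T^\N\times\T^\N$. Fix a complete compatible metric on the Polish group $\Aut(N)$. By compactness, there are $\delta_k\in\,]0,1]$ such that $\gamma_{k+1}(\omega,z)$ and $\gamma_k(\omega,z)$ are at distance at most $2^{-k}$ whenever $|z_k-1|\leq\delta_k$.

If $|z_k-1|\leq\delta_k$ for all large $k$, then $\gamma_k(\omega,z)$ converges in $\Aut(N)$. Its limit conjugates $\theta^\omega$ to $\theta^{z\omega}$. So the isomorphism class of $M_\omega$ is constant on the orbits of the continuous action of the real Banach space $c_0$ on $\T^\N$ given by
$$(t\cdot\omega)_k=e^{{\rm i}\delta_kt_k}\omega_k.$$

This action is turbulent. Its orbits are dense. They are meager, since they lie in asymptotic classes, which are meager. Finally, let $O$ be a basic neighborhood of $\omega$ which is a product of arcs and circles. Every point of $O$ differing from $\omega$ in finitely many coordinates can be reached from $\omega$, inside $O$, by arbitrarily small steps in $c_0$. So local orbits are somewhere dense.

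Hjorth's theorem \cite[Theorem 3.18]{hjorth} says that a Borel assignment of countable structures which is constant up to isomorphism on the orbits of a turbulent action is constant up to isomorphism on a comeager set. A classification of the $M_\omega$ by countable structures would therefore give a comeager isomorphism class. By assertion (3), every class is meager.
\end{proof}

\section{Remark}\label{remark}

The hyperfiniteness of $R$ served only to identify $p_0Np_0$ with $L(\F_\infty)$. Every type ${\rm III_1}$ factor contains the injective one with a faithful normal conditional expectation \cite{HM}. So every ${\rm II_\infty}$ factor with a trace-scaling flow carries the data of Notation \ref{base}. The same proof therefore gives the following statement. If $Q$ is a ${\rm II_1}$ factor and $Q\otimes B(\ell^2)$ has a trace-scaling flow, then $(Q\ast L(\F_\infty))\otimes B(\ell^2)$ has continuum many pairwise non-conjugate ones, and they are not classifiable by countable structures.

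We do not know whether the factors $M_\omega$ embed with expectation into a free Araki-Woods factor. Step (2) of Proposition \ref{rigid} needs the uniqueness of almost central vectors, which Lemma \ref{gap} provides only for coarse embeddings.

\begin{thebibliography}{99}

\bibitem{BHV} {\sc B. Bekka, P. de la Harpe \& A. Valette}, {\it Kazhdan's property (T).} Cambridge University Press, 2008.

\bibitem{CN} {\sc S. Chakraborty \& S. Novac}, {\it Non-uniqueness of continuous trace-scaling flows on certain full factors.} Preprint (2026), arXiv:2608.15385.

\bibitem{connes74} {\sc A. Connes}, {\it Almost periodic states and factors of type ${\rm III_1}$.} J. Funct. Anal. {\bf 16} (1974), 415--445.

\bibitem{connes75} {\sc A. Connes}, {\it Outer conjugacy classes of automorphisms of factors.} Ann. Sci. \'Ecole Norm. Sup. {\bf 8} (1975), 383--419.

\bibitem{connes76} {\sc A. Connes}, {\it Classification of injective factors.} Ann. of Math. {\bf 104} (1976), 73--115.

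\bibitem{connes80} {\sc A. Connes}, {\it A factor of type ${\rm II_1}$ with countable fundamental group.} J. Operator Theory {\bf 4} (1980), 151--153.

\bibitem{dykema93} {\sc K. Dykema}, {\it Free products of hyperfinite von Neumann algebras and free dimension.} Duke Math. J. {\bf 69} (1993), 97--119.

\bibitem{dykema97} {\sc K. Dykema}, {\it Free products of finite-dimensional and other von Neumann algebras with respect to non-tracial states.} Fields Inst. Commun. {\bf 12}, Amer. Math. Soc., 1997, 41--88.

\bibitem{DR} {\sc K. Dykema \& F. R\u{a}dulescu}, {\it Compressions of free products of von Neumann algebras.} Math. Ann. {\bf 316} (2000), 61--82.

\bibitem{haagerup} {\sc U. Haagerup}, {\it Connes' bicentralizer problem and uniqueness of the injective factor of type ${\rm III_1}$.} Acta Math. {\bf 158} (1987), 95--148.

\bibitem{HM} {\sc U. Haagerup \& M. Musat}, {\it Classification of hyperfinite factors up to completely bounded isomorphism of their preduals.} J. Reine Angew. Math. {\bf 630} (2009), 141--176.

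\bibitem{harrow} {\sc A. W. Harrow}, {\it Quantum expanders from any classical Cayley graph expander.} Quantum Inf. Comput. {\bf 8} (2008), 715--721.

\bibitem{HN} {\sc M. Hartglass \& B. Nelson}, {\it Free products of finite-dimensional and other von Neumann algebras in terms of free Araki-Woods factors.} arXiv:1810.01924.

\bibitem{hjorth} {\sc G. Hjorth}, {\it Classification and orbit equivalence relations.} Math. Surveys Monogr. {\bf 75}, Amer. Math. Soc., 2000.

\bibitem{houdayer} {\sc C. Houdayer}, {\it On some free products of von Neumann algebras which are free Araki-Woods factors.} Int. Math. Res. Not. (2007), arXiv:math/0606271.

\bibitem{houdayer2} {\sc C. Houdayer}, {\it A new construction of factors of type ${\rm III_1}$.} J. Funct. Anal. {\bf 242} (2007), 375--399.

\bibitem{HR} {\sc C. Houdayer \& \'E. Ricard}, {\it Approximation properties and absence of Cartan subalgebra for free Araki-Woods factors.} Adv. Math. {\bf 228} (2011), 764--802.

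\bibitem{kesten} {\sc H. Kesten}, {\it Symmetric random walks on groups.} Trans. Amer. Math. Soc. {\bf 92} (1959), 336--354.

\bibitem{openai} {\sc OpenAI}, {\it An isomorphism of the free group factors.} Preprint (2026), github.com/openai/math.

\bibitem{ozawa} {\sc N. Ozawa}, {\it There is no separable universal ${\rm II_1}$-factor.} Proc. Amer. Math. Soc. {\bf 132} (2004), 487--490.

\bibitem{popa} {\sc S. Popa}, {\it On Ozawa's property for free group factors.} Int. Math. Res. Not. (2007), no. 11.

\bibitem{radulescu} {\sc F. R\u{a}dulescu}, {\it A one parameter group of automorphisms of $L(\F_\infty)\otimes B(H)$ scaling the trace.} C. R. Acad. Sci. Paris S\'er. I {\bf 314} (1992), 1027--1032.

\bibitem{ST} {\sc R. Sasyk \& A. T\"ornquist}, {\it The classification problem for von Neumann factors.} J. Funct. Anal. {\bf 256} (2009), 2710--2724.

\bibitem{shlya97} {\sc D. Shlyakhtenko}, {\it Free quasi-free states.} Pacific J. Math. {\bf 177} (1997), 329--368.

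\bibitem{shlya98} {\sc D. Shlyakhtenko}, {\it Some applications of freeness with amalgamation.} J. Reine Angew. Math. {\bf 500} (1998), 191--212.

\bibitem{shlya99} {\sc D. Shlyakhtenko}, {\it $A$-valued semicircular systems.} J. Funct. Anal. {\bf 166} (1999), 1--47.

\bibitem{shlya2004} {\sc D. Shlyakhtenko}, {\it On the classification of full factors of type ${\rm III}$.} Trans. Amer. Math. Soc. {\bf 356} (2004), 4143--4159.

\bibitem{takesaki} {\sc M. Takesaki}, {\it Theory of operator algebras ${\rm II}$.} Encyclopaedia Math. Sci. {\bf 125}, Springer, 2003.

\bibitem{VDN} {\sc D.-V. Voiculescu, K. Dykema \& A. Nica}, {\it Free random variables.} CRM Monograph Series {\bf 1}, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
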